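\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cK}{\mathcal{K}}
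\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ball}{\mathsf{B}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spann}{span}

\begin{document}

\title[Convex domains with large automorphism groups]{Bounded convex domains with a finite-volume quotient or a cocompact automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded convex domains in $\CC^n$, with no assumption on the boundary. We prove that such a domain is symmetric if it has a quotient of finite volume, which settles a folklore conjecture. We reach the same conclusion when the full automorphism group, which need not be discrete or unimodular, acts cocompactly. Both statements extend Frankel's theorem on compact quotients. The first depends on the exact order of growth of the volume of Kobayashi balls. The second depends on a structure theorem: a convex domain without complex lines whose automorphism group acts cocompactly is biholomorphic to a Siegel domain. Boundedness makes this Siegel domain homogeneous, and symmetry is then read off from the mixed root spaces of its normal $j$-algebra.
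\end{abstract}

\maketitle

\section{Introduction}

A bounded symmetric domain is convex in its Harish-Chandra realization, and by a theorem of Borel \cite{Bo} it covers compact manifolds. Frankel \cite{Fr1} proved the converse: a bounded convex domain $B\subset\CC^n$ that covers a compact manifold is symmetric. His hypothesis can be weakened in two ways. One may keep the group discrete and ask only that the quotient have finite volume. Or one may keep the quotient compact and allow the whole group $\Aut(B)$, in which case $B$ is called \emph{quasi-homogeneous}.

That finite volume suffices is a folklore conjecture, discussed in \cite{LW} and recorded as open in \cite{PW1}. The known cases require some regularity of the boundary. Zimmer \cite{Zi} showed that $B$ is biholomorphic to the ball if $\partial B$ is $C^{1,\varepsilon}$. Liu and Wu \cite{LW} treated $C^1$ boundaries under irreducibility assumptions, and Pu and Wang \cite{PW1,PW2} studied piecewise smooth boundaries. Liu and Wu also obtained symmetry when the fundamental group is irreducible and $B$ is assumed to have a one-parameter group of automorphisms. The difficulty is to produce such a group, since the orbits of a non-cocompact group might accumulate only at corners of $B$.

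For quasi-homogeneous domains we know of no general result in the literature. The special case of a transitive group is a question usually attributed to Gindikin. Kai \cite{Ka} answered it for the images of Cayley transforms, and Mok and Tsai \cite{MT} classified the convex realizations of the irreducible symmetric domains of rank at least two.

We solve both problems. For finite volume the result is Theorem \ref{finite}:
\[
B\text{ has a quotient of finite volume}\iff B\text{ is symmetric}.
\]
The volume may be that of Bergman, K\"ahler--Einstein or Kobayashi--Eisenman, and the discrete group may have torsion. The main new point is that Kobayashi balls of radius $R$ have volume comparable to $e^{2nR}$ (Proposition \ref{growth}). A counting argument then gives orbit points which are as close to $\partial B$ as the Schwarz lemma permits. Rescaling at these points produces a half-plane of translations (Proposition \ref{translation}), and this splits off a symmetric factor (Proposition \ref{split}).

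In the cocompact case we begin with a convex domain $D$ without complex lines, bounded or not. Theorem \ref{siegel} says:
\[
D\text{ is quasi-homogeneous}\iff
\begin{array}{c}D\text{ is biholomorphic to a Siegel domain whose}\\ \text{linear automorphisms act cocompactly on its cone.}\end{array}
\]
Such a domain need not be symmetric (Example \ref{tube}). For a bounded convex domain, however, Theorem \ref{main} gives
\[
B\text{ is quasi-homogeneous}\iff B\text{ is symmetric}.
\]

The last step of this second part uses a dichotomy from the work of Andrada and N\'u\~nez Sullca \cite{AN} on $\varphi$-symmetric Sasakian Lie algebras. They pass to the K\"ahler quotient by the Reeb flow and then examine a distinguished root of a normal $j$-algebra. Either the mixed root spaces attached to this root vanish and a complex hyperbolic factor splits off, or a single mixed root vector obstructs the property under study. Here the Reeb field has an analogue in a canonical space of commuting translations (Proposition \ref{canonical}), whose K\"ahler quotients turn out to be flat. The dichotomy is then applied to the flat connection of a convex realization: one mixed root vector forces the realization to be a M\"obius map along the distinguished root (Proposition \ref{mixed}).

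We also use Frankel's rescaling method \cite{Fr1,Fr2} and Suffridge's midpoint argument \cite{Su}. Section \ref{sec:finite} follows the scheme of Frankel and Nadel \cite{Fr1,Na,Fr3}, in which semisimplicity precedes splitting. Section \ref{sec:cocompact} is independent of it, and Section \ref{sec:ex} discusses the hypotheses.

\section{Preliminaries}

\subsection{Convex domains}
We write $\Delta$ for the unit disc and $\HH$ for the upper half-plane. A convex domain $D\subset\CC^n$ is \emph{proper} if it contains no complex affine line. Its Kobayashi distance $k$ is normalized by $k_\Delta(0,r)=\operatorname{artanh}r$. The open balls of $k$ are denoted by $\ball(p,R)$, and the Kobayashi norm of a vector $\xi$ at $p$ by $|\xi|_p$. Let $\delta(p;\xi)$ be the largest $r$ with $p+r\Delta\xi\subset D$. The letters $c,C$ denote positive constants, and $d^c=i(\bar\partial-\partial)$.

\begin{theorem}\label{facts}
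Let $D$ be a proper convex domain.
\begin{enumerate}
\item[(a)] \textup{(\cite{Le,BS,JP})} $D$ is biholomorphic to a bounded domain. Closed Kobayashi balls are compact and convex, any two points lie on an isometrically embedded holomorphic disc, and
\[
\frac1{2\delta(p;\xi)}\le|\xi|_p\le\frac1{\delta(p;\xi)}.
\]
\item[(b)] \textup{(\cite{Le,De})} If $D$ is bounded, then $g_p=\log\tanh k(p,\cdot)$ is plurisubharmonic. For $t>0$, the measure $(dd^c\max(g_p,-t))^n$ has mass $(2\pi)^n$ and is carried by $\{g_p=-t\}$.
\item[(c)] \textup{(\cite{Fr2,NA})} There is $s>0$ such that for each $p\in D$ some injective holomorphic map $D\to\CC^n$ sends $p$ to $0$ and has its image between the Euclidean balls of radii $s$ and $1$ about $0$.
\item[(d)] \textup{(\cite{Ye}, using (c))} The Bergman metric and the complete K\"ahler--Einstein metric with Ricci curvature $-1$ are bi-Lipschitz to the Kobayashi metric and have bounded curvature.
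\end{enumerate}
\end{theorem}

By (c) and (d), the three volumes named in the introduction are comparable, and balls of a fixed radius have volume bounded below. Riemannian notions will refer to the K\"ahler--Einstein metric.

The group $G=\Aut(D)$ is a Lie group acting properly. We identify its Lie algebra $\g$ with the space of complete holomorphic vector fields. These are Killing fields, so
\[
\|Y\|_p^2:=|Y(p)|^2+|\nabla Y(p)|^2
\]
defines an inner product on $\g$. The tensor $\nabla^2Y$ is a contraction of $Y$ with the curvature, and therefore
\begin{equation}\label{jet}
\|Y\|_q\le e^{Ck(p,q)}\|Y\|_p\qquad(Y\in\g,\ p,q\in D).
\end{equation}

\subsection{Convex realizations}
A \emph{convex realization} of $D$ is an injective holomorphic map $F\colon D\to\CC^n$ with convex image. We attach to it the symmetric tensor
\[
\Gamma^F_p(\xi,\eta):=dF_p^{-1}\,d^2F_p(\xi,\eta),
\]
which does not change when $F$ is followed by an invertible affine map. Fix $o\in D$, and let $\cK$ be the set of convex realizations normalized by $F(o)=0$ and $dF_o=\mathrm{Id}$. The next lemma is essentially due to Frankel \cite{Fr1,Fr2}.

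\begin{lemma}\label{compact}
Every convex realization satisfies $|\Gamma^F_p(\xi,\xi)|_p\le16|\xi|_p^2$. The set $\cK$ is compact for locally uniform convergence. If $F_j\to F$ in $\cK$ and $q_j\in F_j(D)$ converge to $q$, then $q\in\overline{F(D)}$.
\end{lemma}

\begin{proof}
Write $F(p+\zeta\delta(p;\xi)\xi)=\sum a_m\zeta^m$ for $\zeta\in\Delta$. Averaging over $\zeta=re^{i\theta}$ against the density $1+\cos(2\theta-\alpha)$ shows that $a_0+\frac12r^2e^{i\alpha}a_2\in F(D)$. So $a_2$ has Kobayashi norm at most $2$, and Theorem \ref{facts}(a) gives the inequality.

By Gronwall's lemma, $dF$ and $dF^{-1}$ are locally bounded, uniformly on $\cK$. Every sequence in $\cK$ thus has a subsequence with an injective limit. The image of the limit is convex, because the image of each closed Kobayashi ball is a limit of convex sets.

Finally, the domains $F_j(D)$ contain a common ball about $0$. For $0<t<1$ the points $tq_j$ therefore stay at bounded Kobayashi distance from $0$, and so $tq\in F(D)$.
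\end{proof}

\subsection{Semicomplete vector fields}
Let $\cG$ be the set of \emph{semicomplete} holomorphic vector fields on $D$, that is, those whose flow exists for all positive times. The following facts are standard; compare \cite{RS}.

\begin{lemma}\label{semi}
Let $\psi_j\colon D\to D$ be holomorphic and $\varepsilon_j\to0^+$. If $(\psi_j-\mathrm{id})/\varepsilon_j\to X$ locally uniformly, then $X\in\cG$. The set $\cG$ is a closed convex cone, $\cG\cap-\cG=\g$, and $\g\cap i\g=0$.
\end{lemma}

\begin{proof}
We have $k(p,\psi_j^mp)\le m\,k(p,\psi_jp)\le Cm\varepsilon_j$. For $m\varepsilon_j\le t$ these Euler polygons stay in a compact set, so they converge to an integral curve of $X$ on $[0,t]$. Applying this to compositions of flows shows that $\cG$ is a convex cone, and a diagonal argument shows that it is closed. If $X$ and $iX$ are complete, the orbits of $X$ are entire curves, and hence are points.
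\end{proof}

It follows that
\[
W:=\{Y\in\g:\ iY\in\cG\}
\]
is a closed convex $G$-invariant cone containing no line. The flow of $Y\in W$ is defined for all complex times in $\overline\HH$.

\begin{definition}
An element of $W$ is a \emph{translation} if it is a constant vector field in some convex realization of $D$. The $G$-invariant set of translations is denoted by $\cT$.
\end{definition}

\subsection{Siegel domains and normal \texorpdfstring{$j$}{j}-algebras}
Let $\Omega$ be an open convex cone without lines in a real vector space $V$, and let $\Omega^*=\{\lambda\in V^*:\lambda\ge0\text{ on }\Omega\}$. Let $U$ be a complex vector space, and let $Q\colon U\times U\to V_\CC$ be Hermitian with $Q(u,u)\in\overline\Omega\setminus\{0\}$ for $u\ne0$. The \emph{Siegel domain}
\[
D(\Omega,Q)=\{(z,u)\in V_\CC\oplus U:\ \Imm z-Q(u,u)\in\Omega\}
\]
is a proper convex domain. It is preserved by the maps
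\begin{equation}\label{heis}
(z,u)\mapsto\big(z+b+2iQ(u,a)+iQ(a,a),\,u+a\big)\qquad(b\in V,\ a\in U).
\end{equation}
It is also preserved by the group $G(\Omega,Q)$ of pairs $(A,A')\in\Aut(\Omega)\times\mathrm{GL}(U)$ with $AQ(u,u)=Q(A'u,A'u)$, where $\Aut(\Omega)$ is the group of linear automorphisms of $\Omega$.

We take three facts from \cite{Vi}. The cone $\Omega$ has an $\Aut(\Omega)$-invariant Riemannian metric. There is a diffeomorphism $y\mapsto y^*$ from $\Omega$ onto the interior of $\Omega^*$ with $(Ay)^*=y^*\circ A^{-1}$ for $A\in\Aut(\Omega)$. If $\Aut(\Omega)$ is transitive, then $\Omega$ is defined by finitely many polynomial inequalities.

\begin{theorem}[{\cite{VGP,PS}; see \cite[Section 2]{Mi}}]\label{nja}
Every bounded homogeneous domain is biholomorphic to a Siegel domain $D(\Omega,Q)$ on which the group of a normal $j$-algebra $\s=\aaa\oplus\n$, $\n=[\s,\s]$, acts affinely and simply transitively, with the following properties.
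\begin{enumerate}
\item[(a)] The subalgebra $\aaa$ is abelian, with a basis $h_1,\dots,h_r$ dual to the distinguished roots $\epsilon_1,\dots,\epsilon_r$. The ideal $\n$ is the sum of the root spaces $\n_{\epsilon_k}=\R x_k$ and $U_k=\n_{\epsilon_k/2}$, and of the \emph{mixed} root spaces $V_{jk}=\n_{(\epsilon_j+\epsilon_k)/2}$ and $\n_{(\epsilon_j-\epsilon_k)/2}$ for $j<k$.
\item[(b)] The map $T\mapsto[T,x_k]$ is an isomorphism from $\n_{(\epsilon_j-\epsilon_k)/2}$ onto $V_{jk}$.
\item[(c)] $V=\bigoplus\R x_k\oplus\bigoplus V_{jk}$ and $U=\bigoplus U_k$. Moreover $Q(U_k,U_k)\subset\CC x_k$, and $Q(U_j,U_k)\subset(V_{jk})_\CC$ for $j<k$.
\item[(d)] The group of $\aaa\oplus\bigoplus\n_{(\epsilon_j-\epsilon_k)/2}$ acts on $D(\Omega,Q)$ by the adjoint representation, and $\Omega$ is the orbit of $e=x_1+\dots+x_r$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Hano \cite{Ha}]\label{hano}
A bounded domain with a transitive connected unimodular Lie group of automorphisms is symmetric.
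\end{theorem}

\section{The case of finite volume}\label{sec:finite}

In this section $B\subset\CC^n$ is a bounded convex domain containing $o=0$, and $m$ is its Minkowski functional, so that $B=\{m<1\}$.

\subsection{The volume of Kobayashi balls}
The next lemma iterates an integration by parts of the type used by Donnelly and Fefferman \cite{DF}.

\begin{lemma}\label{sublevel}
There is $C>0$ such that every continuous plurisubharmonic function $u\colon B\to[-1,0)$ tending to $0$ at $\partial B$ satisfies
\[
\vol\{u<-t\}\le C\,t^{-n}\int_B(dd^cu)^n\qquad(t>0).
\]
\end{lemma}

\begin{proof}
Let $\kappa(\cdot,\cdot)$ be the Bergman kernel, $\kappa(p)=\kappa(p,p)$, and $\omega=dd^c\log\kappa$. Let $q\in p+\frac12\delta(p;\xi)\Delta\xi$. The homothety with centre $2q-p$ and ratio $\frac12$ maps $B$ into itself and $p$ to $q$. Hence $\kappa(q)\le4^n\kappa(p)$, and $|\kappa(q,p)|\le2^n\kappa(p)$. Cauchy's estimate gives $|\partial_\xi\log\kappa(p)|\le C|\xi|_p$, that is,
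\[
d\log\kappa\wedge d^c\log\kappa\le C\omega .
\]

Choose a smooth nonincreasing function $\theta$ with $|\theta'|\le2$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Put $\chi=\theta(u/t)$ and $T=\omega^j\wedge(dd^cu)^{n-1-j}$, and suppose first that $u$ is smooth. Stokes' theorem gives
\[
\int\chi^2\omega\wedge T=-2\int\chi\,d\chi\wedge d^c\log\kappa\wedge T.
\]
By the Cauchy--Schwarz inequality and Stokes' theorem again,
\[
\int\chi^2\omega\wedge T\le C\int d\chi\wedge d^c\chi\wedge T
\le-\frac{2C}t\int d\chi\wedge d^cu\wedge T=\frac{2C}t\int\chi\,dd^cu\wedge T .
\]
The inequality between the outer terms extends to continuous $u$ by regularization, since these measures are continuous under locally uniform convergence \cite{BT}. Thus $I_j(t)=\int_{\{u<-t\}}\omega^j\wedge(dd^cu)^{n-j}$ satisfies $I_{j+1}(2t)\le2Ct^{-1}I_j(t)$. Applying this $n$ times proves the lemma.
\end{proof}

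\begin{proposition}\label{growth}
For all $p\in B$, $R\ge2$ and $t>0$,
\[
c\,e^{2nR}\le\vol\ball(p,R)\le C\,e^{2nR},\qquad \vol\{1-m>t\}\le C\,t^{-n}.
\]
\end{proposition}

\begin{proof}
The number $t_R=-\log\tanh R$ is comparable to $e^{-2R}$ for $R\ge1$. The two upper bounds follow from Lemma \ref{sublevel} with $u=\max(g_p,-1)$ and with $u=m-1$. The second function has finite Monge--Amp\`ere mass on $B$ because it is convex on all of $\CC^n$.

For the lower bound let $R\ge1$ and $u=\max(g_p,-t_R)$, so that $|u|\le t_R$. Apply the Chern--Levine--Nirenberg inequality in the charts of Theorem \ref{facts}(c). It gives $\rho\in(0,1)$ such that $(dd^cu)^n$ has mass at most $Ct_R^n$ on every Kobayashi ball of radius $\rho$. The total mass is $(2\pi)^n$ and lies on $\partial\ball(p,R)$. A maximal $\rho$-separated subset of this sphere therefore has at least $ct_R^{-n}$ points. The balls of radius $\rho/2$ about these points are disjoint and lie in $\ball(p,R+1)$.
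\end{proof}

\subsection{Existence of a translation}
For the rest of the section, $n\ge1$ and $\Lambda\subset G=\Aut(B)$ is a discrete subgroup with $\vol(\Lambda\backslash B)<\infty$.

\begin{lemma}\label{fast}
There are $\rho,C_0>0$ such that for each $R\ge2$ some $q\in\Lambda\cdot\ball(o,\rho)$ satisfies
\[
k(o,q)<R,\qquad 1-m(q)\le C_0e^{-2R}.
\]
\end{lemma}

\begin{proof}
Let $E=\Lambda\cdot\ball(o,1)$ and $E'=B\setminus\Lambda\cdot\ball(o,\rho)$. Consider the pairs in $E\times E'$ at distance less than $R+1$. Computing their volume modulo $\Lambda$ in two ways gives
\[
\int_{\Lambda\backslash E}\vol\big(\ball(p,R+1)\cap E'\big)\,dp=\int_{\Lambda\backslash E'}\vol\big(\ball(q,R+1)\cap E\big)\,dq .
\]
By Proposition \ref{growth},
\[
\vol(\Lambda\backslash E)\,\vol\big(\ball(o,R)\cap E'\big)\le Ce^{2nR}\vol(\Lambda\backslash E').
\]
The last factor tends to $0$ as $\rho\to\infty$. So we can fix $\rho$ such that, for every $R\ge2$, the set $E'$ occupies at most a third of the volume of $\ball(o,R)$. The set $\{1-m>C_0e^{-2R}\}$ has volume at most $CC_0^{-n}e^{2nR}$. For large $C_0$ it also occupies at most a third. Any remaining point of $\ball(o,R)$ will do.
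\end{proof}

\begin{proposition}\label{translation}
The domain $B$ has a nonzero translation. In particular, $W\ne0$.
\end{proposition}

\begin{proof}
We use Julia's lemma in the following form. If $f\colon\HH\to\HH$ is holomorphic, then $\Imm f(iy)/y$ is nonincreasing, and $f(iy)/(iy)$ has a real nonnegative limit as $y\to\infty$.

Let $q_j$ be given by Lemma \ref{fast} with $R=j$. Put $\varepsilon_j=1-m(q_j)$ and $y_j=e^{2k(o,q_j)}$. Then $y_j\to\infty$ and $\varepsilon_jy_j\le C_0$. A supporting hyperplane at $q_j/m(q_j)$ gives a complex affine function $\ell_j\colon B\to\HH$ with
\[
\ell_j(q_j)=i,\qquad \Imm\ell_j(o)=1/\varepsilon_j .
\]
By Theorem \ref{facts}(a) there is a holomorphic map $\sigma_j\colon\HH\to B$ with $\sigma_j(i)=q_j$ and $\sigma_j(iy_j)=o$. Julia's lemma yields
\[
\Imm\ell_j(\sigma_j(iy))\ge y/C_0\qquad(0<y\le y_j).
\]

Choose $\gamma_j\in\Lambda$ with $\gamma_j^{-1}q_j\in\ball(o,\rho)$, and affine maps $L_j$ with $F_j=L_j\circ\gamma_j\in\cK$. After passing to a subsequence, $F_j\to F$ in $\cK$. We may also assume that $\gamma_j^{-1}\circ\sigma_j$ converges to a map $\HH\to B$, and that $\ell_j\circ\gamma_j$ converges to a map $B\to\HH$. Put $D=F(B)$. Then $L_j\circ\sigma_j$ converges to a map $\sigma\colon\HH\to D$, and $\ell_j\circ L_j^{-1}$ converges to an affine function $\ell\colon D\to\HH$. They satisfy $\Imm\ell(\sigma(iy))\ge y/C_0$ for all $y>0$.

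Since $D$ is proper, the linear parts of the affine functions $\ell'\colon D\to\HH$ span the dual of $\CC^n$. By Julia's lemma the limit $v=\lim_{y\to\infty}\sigma(iy)/(iy)$ exists, every $d\ell'(v)$ is real and nonnegative, and $d\ell(v)>0$. The domain $D$ is the intersection of the half-spaces $\{\Imm\ell'>0\}$. Hence $v\neq0$ and $D+\overline\HH v\subset D$.
\end{proof}

\subsection{Semisimplicity}
The semisimplicity below is due to Frankel and Nadel for compact quotients, and to Liu and Wu \cite{LW} for manifold quotients of finite volume. We include a short proof that allows torsion. The argument for the centre is that of Lin \cite{Li}.

\begin{lemma}\label{semisimple}
The identity component $G^0$ is semisimple with trivial centre. If $M'$ denotes its centralizer in $G$, then $M'$ is discrete and $G_1=G^0\times M'$ has finite index in $G$.
\end{lemma}

\begin{proof}
Suppose that $\g$ is not semisimple. Then it has a nonzero abelian $G$-invariant ideal, with a basis $Y_1,\dots,Y_d$. The closed abelian group generated by this ideal has trivial principal isotropy, so the $Y_a$ are independent over $\R$ at a generic point.

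Let $\omega$ be the K\"ahler--Einstein form. The Einstein equation makes $\omega(Y_a,\cdot)$ a constant multiple of $d\operatorname{div}(iY_a)$. The function $\operatorname{div}(iY_a)$ is invariant under the flow of $Y_b$, so $\omega(Y_a,Y_b)=0$. Therefore the holomorphic section $Y_1\wedge\dots\wedge Y_d$ is not identically zero, and its squared norm is a constant multiple of the Gram determinant of the vectors $Y_a(p)$. Let $\varphi(p)$ be the logarithm of this determinant. Since the Ricci curvature is $-1$, Bochner's formula gives
\[
\operatorname{div}\nabla\varphi\ge c>0\qquad\text{where }\varphi>-\infty.
\]

Let $\psi(p)$ be the logarithm of the Gram determinant of the $Y_a$ for $\|\cdot\|_p$. Then $\varphi\le\psi$, and $|\nabla\psi|\le C$ by \eqref{jet}. An element of $G$ changes $\varphi$ and $\psi$ by the same additive constant. So $\nabla\varphi$, $\nabla\psi$ and $\eta=\max(0,1+\varepsilon(\varphi-\psi))$ descend to $\Lambda\backslash B$, for every $\varepsilon>0$. For a compactly supported Lipschitz function $\chi\colon\Lambda\backslash B\to[0,1]$, integration by parts gives
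\begin{align*}
c\int\chi^2\eta&\le-\int_{\{\eta>0\}}\Big(\varepsilon\chi^2\langle\nabla\varphi-\nabla\psi,\nabla\varphi\rangle+2\chi\eta\langle\nabla\chi,\nabla\varphi\rangle\Big)\\
&\le\frac1{4\varepsilon}\int\big(\varepsilon C+2|\nabla\chi|\big)^2 .
\end{align*}
By completeness we may let $\chi\to1$ with $\sup|\nabla\chi|\to0$. Then $c\int\eta\le\frac14\varepsilon C^2\vol(\Lambda\backslash B)$. This is absurd for small $\varepsilon$, since $\eta\to1$ almost everywhere. So $\g$ is semisimple.

The subgroup $G_1$ of elements acting on $\g$ by inner automorphisms has finite index in $G$. It centralizes every central element $\gamma$ of $G^0$. Consider
\[
u(p)=\sup\{|f(\gamma p)-f(p)|:\ f\colon B\to\overline\Delta\text{ holomorphic}\}.
\]
This function is continuous, bounded, plurisubharmonic and $G_1$-invariant. Bounded subharmonic functions on a complete quotient of finite volume are constant, so $u$ is constant. If $f$ is extremal at $o$, the maximum principle shows that $f\circ\gamma-f$ is constant. Iterating $\gamma$ shows that this constant is zero, because $f$ is bounded. Thus $u=0$ and $\gamma=\mathrm{id}$. It follows that $G_1=G^0\times M'$, with $M'$ discrete.
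\end{proof}

\subsection{The symmetric factor}
Let $\h=\spann W$, a nonzero ideal of $\g$, and let $H\subset G^0$ be the corresponding connected subgroup. By Lemma \ref{semisimple},
\[
G_1=H\times M,\qquad M=M^0\times M',
\]
where $M^0$ is the product of the remaining simple factors of $G^0$. We replace $\Lambda$ by $\Lambda\cap G_1$. Let $K$ be a maximal compact subgroup of $H$, with Cartan decomposition $\h=\kk\oplus\pp$, and put $X=H/K$.

\begin{proposition}\label{split}
The space $X$ is a bounded symmetric domain of positive dimension. There is a closed connected $M$-invariant complex submanifold $N\subset B$ such that
\[
\iota\colon X\times N\to B,\qquad\iota(hK,q)=hq,
\]
is a biholomorphism. Moreover, $N$ is the intersection of $B$ with a complex affine subspace.
\end{proposition}

\begin{proof}
\emph{A retraction.} Averaging over $K$, we find a $K$-fixed vector $Z$ in the interior of $W$ in $\h$. Since $W$ contains no line, $Z\ne0$ and the stabilizer of $Z$ in $H$ is compact. So this stabilizer is $K$, the vector $Z$ is central in $\kk$, and $\ad Z$ is invertible on $\pp\ne0$. After a small perturbation in the centre of $\kk$ and a rescaling, the flow of $Z$ has period $2\pi$. Setting $e^{iw}\cdot p=\exp(wZ)p$, we obtain an action of $\overline\Delta\setminus\{0\}$ on $B$.

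The fixed set $N$ of this action is nonempty. Indeed, the closed balls of a large radius about the points of a circle orbit meet in a nonempty compact convex invariant set, and Brouwer's theorem applies to an irrational rotation. Consequently every orbit of $\overline\Delta\setminus\{0\}$ is relatively compact, and the action extends holomorphically to $\zeta=0$. The map $\varrho(p)=0\cdot p$ is a holomorphic retraction onto $N$ that commutes with $K\times M$. In particular, $N$ is a closed connected submanifold.

For $Y\in\kk$ and small $\varepsilon$ we have $Z\pm\varepsilon Y\in W$. Since $Z$ vanishes on $N$, both $Y$ and $iY$ are complete on $N$, and so $Y$ vanishes there. Thus $K$ fixes $N$ pointwise, $\varrho$ is $K$-invariant, and $\iota$ is well defined.

\emph{Complex structures.} Regard $\pp_\CC$ as a space of holomorphic vector fields. It is spanned by fields $Y$ satisfying
\[
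Y(\zeta\cdot p)=\zeta^{l}\,\zeta_*\big(Y(p)\big)
\]
for some integer $l\ne0$. This identity holds for $|\zeta|=1$, and hence for $0<|\zeta|\le1$. Write $\pp_\CC=\pp^+\oplus\pp^-$ according to the sign of $l$. Letting $\zeta\to0$, we see that $\pp^+$ vanishes on $N$ and that $d\varrho$ annihilates $\pp^-$.

Give $X$ the Hermitian symmetric structure whose $(0,1)$-vectors at the origin form $\pp^+$. Then $\iota$ is holomorphic, and for each $p$ the map $hK\mapsto\varrho(h^{-1}p)$ is antiholomorphic. Therefore $\varrho(h^{-1}p)$ is $1$-Lipschitz in each of the variables $hK$ and $p$, for the Kobayashi distances.

\emph{Surjectivity.} By \eqref{jet}, $p\mapsto\|\cdot\|_p$ is a Lipschitz map from $B$ to the nonpositively curved symmetric space of inner products on $\h$. It is $H$-equivariant and $M$-invariant. The $H$-orbit of the Cartan inner product is a closed totally geodesic copy of $X$. Composing with the nearest point projection, we get a Lipschitz, $H$-equivariant and $M$-invariant map $\pi\colon B\to X$. It sends $N$ to the origin, which is the only point of $X$ fixed by $K$. Define
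\[
r\colon B\to X\times N,\qquad r(p)=\big(hK,\varrho(h^{-1}p)\big),\quad\text{where }hK=\pi(p).
\]
Then $r$ is Lipschitz and $G_1$-equivariant, and $r\circ\iota=\mathrm{id}$. In particular $\iota$ is a closed embedding, and $\Lambda$ acts properly on $X\times N$.

We claim that $r$ is proper. Otherwise there are infinitely many disjoint balls $\ball(p_j,1)$ with $r(p_j)$ bounded. Their union $E$ has infinite volume, and $r(E)$ is bounded. So only finitely many $\gamma\in\Lambda$ satisfy $\gamma E\cap E\ne\emptyset$. This contradicts $\vol(\Lambda\backslash B)<\infty$.

Let $d=\dim_\R(X\times N)$. On cohomology with compact supports we have $\iota^*r^*=\mathrm{id}$, so $H^d_c(B)\ne0$. As $B$ is homeomorphic to $\R^{2n}$, we get $d=2n$. The image of $\iota$ is then open and closed, and $\iota$ is a biholomorphism.

\emph{Convexity of $N$.} Realize $X$ as a bounded convex domain, and let $q(t)$ be a germ of holomorphic curve in $N$. For small complex $t$, the formula
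\[
\psi_t(x)=\operatorname{pr}_X\iota^{-1}\Big(\tfrac12\iota(x,q(t))+\tfrac12\iota(x,q(-t))\Big)=x+t^2A(x)+O(t^4)
\]
defines a holomorphic self-map of $X$. By Lemma \ref{semi}, every complex multiple of $A$ is semicomplete, so $A=0$. At the origin of $X$ this says that the vector $q''(0)\in\CC^n$ is tangent to $N$. Hence $N$ is open in a complex affine subspace. Being closed in $B$, it is the whole intersection of $B$ with that subspace.
\end{proof}

\begin{theorem}\label{finite}
A bounded convex domain $B\subset\CC^n$ is symmetric if and only if $\vol(\Lambda\backslash B)<\infty$ for some discrete subgroup $\Lambda\subset\Aut(B)$.
\end{theorem}

\begin{proof}
($\Rightarrow$) Every connected semisimple Lie group with trivial centre has a cocompact lattice \cite{Bo}.

\smallskip\noindent
($\Leftarrow$) We use induction on $n$, the case $n=0$ being trivial. By Proposition \ref{split}, $B\cong X\times N$, where $X$ is symmetric and $N$ is a bounded convex domain of smaller dimension.

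The group $G_1$ is unimodular, so the volume of $B$ induces a quotient measure $\nu$ on $G_1\backslash B$. For every discrete $\Lambda'\subset G_1$,
\[
\vol(\Lambda'\backslash B)=\vol(\Lambda'\backslash G_1)\,\nu(G_1\backslash B).
\]
Taking $\Lambda'=\Lambda$ shows that $\nu$ is finite. Now take $\Lambda'=\Lambda_H\times\Lambda_0\times M'$, where $\Lambda_H\subset H$ and $\Lambda_0\subset M^0$ are lattices. Then $\Lambda'\backslash B$ has finite volume. The metric of $X\times N$ is a product, so the discrete group $\Lambda_0\times M'$ has finite covolume on $N$. By induction $N$ is symmetric, and hence so is $B$.
\end{proof}

\section{The cocompact case}\label{sec:cocompact}

\subsection{A canonical space of translations}
In this subsection $D$ is an arbitrary proper convex domain. Let $v$ be a constant field with $D+\overline\HH v\subset D$. Given $p\in D$, choose $\varepsilon>0$ with $p-i\varepsilon v\in D$. For $t=\Imm w\ge0$ we have
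\begin{equation}\label{halfplane}
k(p,p+wv)=O\big(\log(2+|w|)\big),\quad|v|_{p+wv}\le\frac1{t+\varepsilon},\quad|\xi|_p\le\frac{t+\varepsilon}\varepsilon\,|\xi|_{p+wv}.
\end{equation}
The first two estimates come from the half-plane $p-i\varepsilon v+\HH v$. For the third, translate $p+wv$ to $p+itv$, and apply the homothety with centre $p-i\varepsilon v$ that maps this point to $p$.

\begin{lemma}\label{nilpotent}
If $v\in\cT$, then $\ad v$ is nilpotent.
\end{lemma}

\begin{proof}
We may assume that $v$ is constant on $D$. Let $Y\in\g+i\g\cong\g_\CC$ be nonzero with $\partial_vY=\alpha Y$. Then $Y(p+wv)=e^{\alpha w}Y(p)$. By \eqref{jet} and \eqref{halfplane}, this grows at most polynomially on $\overline\HH$. Hence $\alpha\in i[0,\infty)$. Since $\bar\alpha$ is also an eigenvalue, $\alpha=0$.
\end{proof}

\begin{lemma}\label{straight}
Finitely many commuting translations are constant in one and the same convex realization.
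\end{lemma}

\begin{proof}
Let $F_0$ be a convex realization and $v\in\cT$. We show that $v$ is constant in some limit $F$ of the normalizations $F_x\in\cK$ of $F_0\circ\exp(xv)$, $x\in\R$. A field that commutes with $v$ and is constant in $F_0$ is constant in every such limit. The lemma then follows by induction.

We may assume that $v$ is constant on the source $D$. For $F\in\cK$ put $X^F=\Gamma^F(v,v)$. For real $t$, the self-maps
\[
p\mapsto F^{-1}\Big(\tfrac12F(p+tv)+\tfrac12F(p-tv)\Big)=p+\tfrac12t^2X^F(p)+O(t^4)
\]
show that $X^F\in\cG$. By Lemma \ref{compact} and \eqref{halfplane},
\begin{equation}\label{decay}
|X^F(p+wv)|_p\le\frac{16}{\varepsilon(\Imm w+\varepsilon)} .
\end{equation}
We have $X^{F_x}(p)=X^{F_0}(p+xv)$. Cauchy's theorem on the rectangle $[-R,R]+i[0,R]$ therefore gives
\[
\frac1{2R}\int_{-R}^RX^{F_x}(p)\,dx=O\Big(\frac{\log R}R\Big).
\]
Let $\nu$ be a weak limit, as $R\to\infty$, of the corresponding probability measures on $\cK$. Then $\int X^F\,d\nu(F)=0$.

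Fix $F$ in the support of $\nu$. The integral over a neighbourhood of $F$ is the negative of the integral over its complement, so it lies in $-\cG$. Dividing by the measure of the neighbourhood and shrinking it, we get $X^F\in\cG\cap-\cG=\g$. By Lemma \ref{nilpotent}, $X^F(p+wv)$ is a polynomial in $w$, and \eqref{decay} forces $X^F=0$.

Thus $F(p+wv)=F(p)+w\,dF_p(v)$. The holomorphic map $p\mapsto dF_p(v)$ takes its values in the space of directions of the real lines contained in $F(D)$. This space contains no complex line, so the map is constant.
\end{proof}

\begin{proposition}\label{canonical}
There are an abelian subalgebra $V\subset\g$ spanned by translations, and a closed subgroup $P\subset G$ containing $\exp V$ and normalizing $V$, such that $G/P$ is compact. No abelian subalgebra spanned by translations has larger dimension than $V$.
\end{proposition}

\begin{proof}
Let $\mathfrak r$ be the radical of $\g$. In the semisimple algebra $\g/\mathfrak r$, the maximal subalgebras consisting of nilpotent elements are conjugate under inner automorphisms \cite{Mo}. Their normalizers are the minimal parabolic subgroups, which are cocompact. Let $\bb\subset\g$ be the preimage of one such subalgebra, and let $P$ be the normalizer of $\bb$ in $G$. Then $\bb$ is solvable and $G/P$ is compact.

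By Lie's theorem, the elements of $\bb$ that are $\ad$-nilpotent on $\g$ form a subalgebra $\uu$. Every abelian subalgebra of $\ad$-nilpotent elements of $\g$ is conjugate into $\uu$. Put
\[
V=\spann(\cT\cap\uu).
\]
This space is $P$-invariant, and so it is an ideal of $\bb$.

The cone $W_V=W\cap V$ has nonempty interior in $V$ and contains no line. If $v$ is an interior point, the unipotent maps $e^{t\ad v}$ preserve $W_V\cap(v-W_V)$. This set is compact and has nonempty interior, so $\ad v$ vanishes on $V$. Thus $V$ is abelian. Finally, by Lemma \ref{nilpotent}, an abelian subalgebra spanned by translations is conjugate into $\uu$, and hence into $V$.
\end{proof}

\subsection{The K\"ahler quotients}
Assume now that $G$ acts cocompactly on $D$. Then so does $P$. By Lemma \ref{straight} we may suppose that $V$ consists of constant fields. It is then a totally real subspace of $\CC^n$, and we write $\CC^n=V_\CC\oplus U$. Let $\Omega$ be the interior in $V$ of
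\[
W\cap V=\{v\in V:\ D+iv\subset D\},
\]
and fix $e\in\Omega$. The differential of each $g\in P$ restricts on $V$ to a constant map $A_g\in\Aut(\Omega)$.

\begin{lemma}\label{onto}
The projection of $D$ to $U$ is surjective.
\end{lemma}

\begin{proof}
Suppose that the image $D_1$ is not all of $U$. Some complex line meets $D_1$ in a convex planar domain with nonempty boundary. Let $u_0$ be a point where this boundary is differentiable, and let $ia$ be an inner normal there. Put $a_j=a/j$ and $u_j=u_0+ia_j$. There are compact sets $E_j$ exhausting $\{\Imm w>-1\}$ with $u_j+E_ja_j\subset D_1$ for large $j$.

Since $\Omega$ is open in $V$, we can choose $t_j$ so large that $p_j=(it_je,u_j)$ satisfies $p_j+E_ja_j\subset D$. On the other hand, $p_j-i(a_j+z)\notin D$ for every $z\in V_\CC$. For large $j$ we thus have
\[
|a_j|_{p_j}\le2,\qquad|a_j+z|_{p_j}\ge\tfrac12\quad(z\in V_\CC).
\]

Choose $g_j\in P$ with $g_j^{-1}p_j$ bounded, and affine maps $L_j$ with $L_j\circ g_j\in\cK$. Then $dL_j(V)=V$, and the fields in $V$ are constant in each realization $L_j\circ g_j$. Along a subsequence, $L_j\circ g_j\to F$, $g_j^{-1}p_j\to p$ and $dL_j(a_j)\to a_\infty$. The inequalities above give $a_\infty\notin V_\CC$.

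By Lemma \ref{compact}, $F(p)+wa_\infty\in\overline{F(D)}$ whenever $\Imm w>-1$. Convexity gives $F(D)+\overline\HH a_\infty\subset F(D)$. So $V\oplus\R a_\infty$ is an abelian subalgebra spanned by translations, contrary to Proposition \ref{canonical}.
\end{proof}

The next lemma has a counterpart for affine groups in the work of Vey \cite{Ve}.

\begin{lemma}\label{slices}
There is a map $q\colon U\to V$ such that $D=\{(z,u):\Imm z-q(u)\in\Omega\}$. The function $\lambda\circ q$ is convex for every $\lambda\in\Omega^*$.
\end{lemma}

\begin{proof}
For $p\in D$ let $S_p=\{y\in V:p+iy\in D\}$. This open convex set has recession cone $\overline\Omega$, and $S_{gp}=A_gS_p$ for $g\in P$. Fix $p$, and fix $\lambda$ in the interior of $\Omega^*$. Then $\lambda$ attains its minimum on $\overline{S_p}$ at some point $y_0$, and $y_0+\Omega\subset S_p$. We prove the reverse inclusion.

Put $p_j=p+i(y_0+e/j)$. Choose $g_j\in P$ such that $p_j'=g_jp_j$ converges, along a subsequence, to some $p'\in D$. The sets $S^j=j(S_p-y_0)-e$ increase with $j$, and $A_j=A_{g_j}/j\in\Aut(\Omega)$ maps $S^j$ onto $S_{p'_j}$. Moreover,
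\[
\Omega-e\subset S^j\subset\{\lambda\ge-\lambda(e)\}.
\]
So the sets $S^j\cap(-\Omega)$ are uniformly bounded and contain a common nonempty open set. The same is true of their images $S_{p'_j}\cap(-\Omega)$. Indeed, if these were not uniformly bounded, a nonzero vector of $-\overline\Omega$ would be a recession direction of $S_{p'}$.

Hence $A_j$ and $A_j^{-1}$ are bounded, and we may assume that $A_j\to A\in\Aut(\Omega)$. Then $AS^l\subset\overline{S_{p'}}$ for every $l$, so $A(S_p-y_0)$ consists of recession directions of $S_{p'}$. This gives $S_p=y_0+\Omega$, and with Lemma \ref{onto} it proves the first assertion. The second follows from the convexity of $D$, because $\lambda(q(u))=\inf\{\lambda(\Imm z):(z,u)\in D\}$.
\end{proof}

In particular $q$ is continuous. Every $g\in P$ has the form $g(z,u)=(A_gz+f_g(u),\phi_g(u))$, with $f_g$ and $\phi_g$ entire, and
\begin{equation}\label{cocycle}
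q\circ\phi_g=A_gq+\Imm f_g .
\end{equation}
In the coordinates $y=\Imm z-q(u)$ and $u$, the quotient $D/V$ is $\Omega\times U$. The element $g$ acts on it by $(y,u)\mapsto(A_gy,\phi_gu)$.

\begin{lemma}\label{transitive}
For each $y\in\Omega$, the stabilizer $P_y$ acts transitively on $U$. The map $q$ is smooth.
\end{lemma}

\begin{proof}
For $\xi\in U$, let $|\xi|_{y,u}$ be the minimum of $|z+\xi|_p$ over $z\in V_\CC$, where $p\in D$ lies over $(y,u)$. This is a continuous $P$-invariant family of norms on $U$. Translation by a vector of $i\Omega$ maps $D$ into itself, so $|\xi|_{ty,u}$ is nonincreasing in $t$. As $t\to\infty$ it tends to $0$, locally uniformly in $u$, because discs of any radius in the direction $\xi$ eventually fit in $D$.

Add to this norm the invariant metric of $\Omega$. We obtain a $P$-invariant length metric on $\Omega\times U$, for which $\Theta_t(y,u)=(ty,u)$ is $1$-Lipschitz when $t\ge1$. The orbits of $P$ are closed, since $P$ acts properly on $D$ and contains $\exp V$. So $(\Omega\times U)/P=D/P$ is a compact metric space.

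The map $\Theta_t$ commutes with $P$ and induces a surjective $1$-Lipschitz self-map of this space. Such a map is an isometry \cite[Theorem 1.6.15]{BBI}. But the distance from $\Theta_t(y,u)$ to $\Theta_t(y,u')$ tends to $0$. Therefore $(y,u)$ and $(y,u')$ lie in the same orbit.

Finally, let $\beta$ be a smooth compactly supported probability density on $P_y$. By \eqref{cocycle},
\[
q=\int_{P_y}A_g^{-1}\big(q\circ\phi_g-\Imm f_g\big)\,\beta(g)\,dg .
\]
The right-hand side is smooth, because the orbit maps $P_y\to U$ are submersions.
\end{proof}

\begin{theorem}\label{siegel}
A proper convex domain is quasi-homogeneous if and only if it is biholomorphic to a Siegel domain $D(\Omega,Q)$ such that $G(\Omega,Q)$ acts cocompactly on $\Omega$.
\end{theorem}

\begin{proof}
($\Leftarrow$) The maps \eqref{heis} act transitively on each level set of $\Imm z-Q(u,u)$.

\smallskip\noindent
($\Rightarrow$) For $y\in\Omega$ consider the semipositive form $\omega_y=dd^c(y^*\circ q)$ on $U$. By \eqref{cocycle},
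\[
\phi_g^*\,\omega_{A_gy}=\omega_y,\qquad\omega_{ty}=t^{-1}\omega_y .
\]
In particular, $\omega_y$ is invariant under the transitive group $P_y$.

We first show that $\omega_y$ is nondegenerate. Otherwise its kernel has constant positive rank and defines a foliation with complex leaves. The function $\psi=y^*\circ q$ is convex, so this kernel lies in the kernel of its real Hessian. Thus $d\psi$ is constant on the leaves, and the closed convex set $\Phi=\{u:d\psi_u=d\psi_0\}$ is a union of leaves. A minimal face of $\Phi$ is a real affine subspace. By the mean value property, it contains every holomorphic disc in $\Phi$ centred on it. So this face contains a complex line, and hence $\Phi$ contains a line $\CC a$.

Now $\psi$ is affine on $\CC a$. For $\lambda\in\Omega^*$ and small $\varepsilon>0$, both $\varepsilon\lambda\circ q$ and $\psi-\varepsilon\lambda\circ q$ are convex. It follows that $q$ is affine on $\CC a$, say $q(wa)=q(0)+\Imm(wb)$ with $b\in V_\CC$. Then $D$ contains the complex line $w\mapsto(ie+iq(0)+wb,\,wa)$, a contradiction.

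Thus $\omega_y$ is a homogeneous, and therefore complete, K\"ahler metric. The norm of its curvature tensor is a continuous $P$-invariant function on $\Omega\times U$, so it is bounded. Replacing $y$ by $ty$ multiplies it by $t$. Hence it vanishes, and each $(U,\omega_y)$ is holomorphically isometric to a complex Euclidean space.

Any two of these metrics are bi-Lipschitz, since the $y^*$ are interior points of $\Omega^*$. By Liouville's theorem their flat coordinates differ by affine maps. The $y^*$ span $V^*$, so $dd^cq$ has constant coefficients in these coordinates. We conclude that
\[
q(u)=Q(u,u)+\Imm f(u),
\]
where $f$ is entire, $Q$ is Hermitian, and $Q(u,u)\in\overline\Omega\setminus\{0\}$ for $u\ne0$. The map $(z,u)\mapsto(z-f(u),u)$ carries $D$ onto $D(\Omega,Q)$.

In the flat coordinates each $\phi_g$ is affine, and $(A_g,d\phi_g)\in G(\Omega,Q)$ by \eqref{cocycle}. As $P$ acts cocompactly on $\Omega\times U$, these elements act cocompactly on $\Omega$.
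\end{proof}

\subsection{Convex realizations of a Siegel domain}
Let $F$ be a convex realization of a Siegel domain $D=D(\Omega,Q)$, and write $\Gamma=\Gamma^F$. We extend each $\lambda\in V^*$ complex-linearly to $V_\CC\oplus U$, by zero on $U$. A subscript $U$ denotes the $U$-component.

\begin{lemma}\label{faces}
Let $v\in\overline\Omega$ and $\lambda\in\Omega^*$ satisfy $\lambda(v)=0$. For all $p\in D$, $\xi\in V_\CC\oplus U$ and $a\in U$,
\[
\lambda\,\Gamma_p(v,\xi)=0,\qquad\lambda\,Q\big(\Gamma_p(v,\xi)_U,a\big)=0 .
\]
\end{lemma}

\begin{proof}
Assume $\lambda\ne0$, so that $\lambda(D)\subset\HH$. Take $x\in V$, take $y\in\Omega$ with $\lambda(y)=1$, and put $p(w)=(x+wy+iv,0)$ for $w\in\HH$. Given $\zeta\in\CC$ and $\xi=(b,a)\in V\oplus U$, the points
\[
p_t(w)=p(w)+t(\zeta v+\xi)+it^2Q(a,a)
\]
lie in $D$ for all $w\in\HH$ and all real $t$ with $|t\zeta|<1$. Hence
\[
w\mapsto\lambda F^{-1}\Big(\tfrac12F(p_t(w))+\tfrac12F(p_{-t}(w))\Big)-\lambda(x)
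\]
is a self-map of $\HH$. It is even in $t$ and equals the identity for $t=0$. By Lemma \ref{semi}, its second derivative at $t=0$,
\[
\zeta^2\lambda\Gamma_{p(w)}(v,v)+2\zeta\,\lambda\Gamma_{p(w)}(v,\xi)+\lambda\Gamma_{p(w)}(\xi,\xi)+2i\lambda Q(a,a),
\]
is a semicomplete field on $\HH$ for every $\zeta$.

Divide by $|\zeta|^2$ and let $\zeta\to\infty$ along rays. Every complex multiple of $\lambda\Gamma_{p(w)}(v,v)$ is then semicomplete, so this field vanishes. Dividing next by $|\zeta|$, we find $\lambda\Gamma_{p(w)}(v,\xi)=0$. The points $p(w)$ fill an open subset of $D\cap\{u=0\}$. So the first identity holds on $D\cap\{u=0\}$, for every convex realization.

Apply this to the composition of $F$ with the maps \eqref{heis}, whose differentials fix $v$. At every $p=(z,u)\in D$ we obtain
\[
\lambda\,\Gamma_p(v,\xi)=2i\,\lambda\,Q\big(\Gamma_p(v,\xi)_U,u\big).
\]
The left-hand side is holomorphic in $p$. Differentiating with respect to $\bar u$ gives the second identity, and the first follows.
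\end{proof}

\begin{proposition}\label{homogeneous}
If $F$ is bounded, then $\Aut(\Omega)$ is transitive on $\Omega$. If in addition $G(\Omega,Q)$ acts cocompactly on $\Omega$, then $D$ is homogeneous.
\end{proposition}

\begin{proof}
By \cite{SV}, an endomorphism $A$ of $V$ satisfies $e^{tA}\overline\Omega\subset\overline\Omega$ for all $t\ge0$ if and only if $\lambda(Av)\ge0$ for all pairs $(v,\lambda)$ as in Lemma \ref{faces}. So the real and imaginary parts of the $V_\CC$-component of $\Gamma_p(\cdot,\xi)|_V$ lie in the Lie algebra $\g(\Omega)$ of $\Aut(\Omega)$.

Let $y\in\Omega$, and let $\mu\in V^*$ annihilate $\g(\Omega)y$. Then $\mu\,\Gamma_p(y,\cdot)=0$ for all $p$, and therefore
\[
\frac d{dt}\,\mu\circ dF_{ity}^{-1}=-i\,\mu\,\Gamma_{ity}\big(y,dF_{ity}^{-1}\,\cdot\,\big)=0 .
\]
Thus $\mu=\mu'\circ dF_{ity}$ for a fixed linear functional $\mu'$. Since $F$ is bounded, Cauchy's estimate gives $dF_{ity}|_V=O(1/t)$. Hence $\mu=0$. All orbits of $\Aut(\Omega)$ in $\Omega$ are therefore open, which proves the first assertion.

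Now $\Omega$ is semialgebraic, and so is $G(\Omega,Q)$. This group has finitely many components, so its identity component $L$ acts properly and cocompactly on $\Omega$. By Abels' slice theorem \cite{Ab}, $\Omega\cong L\times_{K_0}S$, where $K_0$ is a maximal compact subgroup of $L$ and $S$ is a manifold without boundary. Here $S$ is compact, and it is contractible because $\Omega$ and $L/K_0$ are. So $S$ is a point. Together with the maps \eqref{heis}, the group $L$ acts transitively on $D$.
\end{proof}

\subsection{Mixed roots and M\"obius maps}
Let $D$ now be a homogeneous Siegel domain as in Theorem \ref{nja}, with a convex realization $F$. We call an index $k$ \emph{linked} if some mixed root space involving $\epsilon_k$ is nonzero. Let $x_k^*\in V^*$ be the coefficient of $x_k$. Since $e^{-t}e^{t\ad h_k}y\to x_k^*(y)x_k$ as $t\to\infty$, we have $x_k\in\overline\Omega$ and $x_k^*\in\Omega^*$.

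Let $j<l$ and $0\ne T\in\n_{(\epsilon_j-\epsilon_l)/2}$. Put $b=[T,x_l]\ne0$ and $\beta=x_j^*\circ\ad T\in V^*$. The form of the roots gives, for some $a\in\R$,
\begin{equation}\label{conic}
v_s:=e^{s\ad T}x_l=x_l+sb+as^2x_j,\qquad
\lambda_s:=x_j^*\circ e^{-s\ad T}=x_j^*-s\beta+as^2x_l^* .
\end{equation}
Here $v_s\in\overline\Omega$, $\lambda_s\in\Omega^*$ and $\lambda_s(v_s)=0$. We have $a>0$ because $\overline\Omega$ contains no line. The functional $\beta$ depends only on the $V_{jl}$-component, and $\beta(b)=2a$. By Theorem \ref{nja}(b), every nonzero functional on $V_{jl}$ arises in this way.

\begin{proposition}\label{mixed}
If $k$ is linked, then $\Gamma(x_k,x_k)=\gamma\,x_k$ for a holomorphic function $\gamma$ on $D$ satisfying
\[
\partial_{x_k}\gamma=\tfrac12\gamma^2 .
\]
\end{proposition}

\begin{proof}
Lemma \ref{faces}, applied to the pairs $(x_k,x_j^*)$, gives
\begin{equation}\label{diag}
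x_j^*\,\Gamma(x_k,\cdot)=0\quad(j\ne k),\qquad\Gamma(x_k,\cdot)_U\in U_k .
\end{equation}
Consider the $V_{jl}$-component of $\Gamma(x_k,x_k)$, with the notation of \eqref{conic}. Lemma \ref{faces} gives $\lambda_s\Gamma(v_s,\cdot)=0$.
\begin{itemize}
\item If $k\notin\{j,l\}$, then $\lambda_s(x_k)=0$. So $\lambda_s\Gamma(x_k,x_k)=0$ for all $s$, and $\beta\,\Gamma(x_k,x_k)=0$.
\item If $k=l$, the coefficient of $s$ in $\lambda_s\Gamma(v_s,x_k)=0$ gives $\beta\,\Gamma(x_k,x_k)=x_j^*\Gamma(b,x_k)=0$.
\item If $k=j$, the coefficient of $s^3$ gives $\beta\,\Gamma(x_k,x_k)=x_l^*\Gamma(b,x_k)=0$.
\end{itemize}
So all these components vanish.

Since $k$ is linked, we can fix $T$ as above with $k\in\{j,l\}$. For $s\ne0$ we have $\lambda_s(x_k)>0$, so $\lambda_sQ$ is positive definite on $U_k$. By \eqref{diag} and Lemma \ref{faces}, $\Gamma(v_s,x_k)_U=0$. The vector $x_k$ lies in the span of these $v_s$, and so $\Gamma(x_k,x_k)_U=0$. We have shown that $\Gamma(x_k,x_k)=\gamma x_k$.

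This conclusion holds for every convex realization and every linked index. Applying it to $F\circ\exp(sT)$ and to the index $l$, we get $\Gamma(v_s,v_s)\wedge v_s=0$. Take the coefficient of $s$ if $k=l$, and of $s^5$ if $k=j$. In both cases, with $x=x_k$,
\[
\Gamma(x,b)\equiv\tfrac12\gamma\,b\pmod{\CC x}.
\]
The symmetry of the third derivative of $F$ gives
\[
\partial_x\Gamma(x,b)+\Gamma\big(x,\Gamma(x,b)\big)=\partial_b\Gamma(x,x)+\Gamma\big(b,\Gamma(x,x)\big).
\]
Modulo $\CC x$ this reads $\big(\frac12\partial_x\gamma+\frac14\gamma^2\big)b=\frac12\gamma^2b$, as required.
\end{proof}

\subsection{The main theorem of the section}

\begin{theorem}\label{main}
A bounded convex domain $B\subset\CC^n$ is symmetric if and only if $\Aut(B)$ acts cocompactly on it.
\end{theorem}

\begin{proof}
($\Rightarrow$) Symmetric domains are homogeneous.

\smallskip\noindent
($\Leftarrow$) By Theorem \ref{siegel} and Proposition \ref{homogeneous}, $B$ is homogeneous. So $B=F(D)$, where $D$ is as in Theorem \ref{nja} and $F$ is a bounded convex realization. By Theorem \ref{hano}, it suffices to show that the character $\tau=\operatorname{tr}\ad$ of $\g$ vanishes. It vanishes on $[\s,\s]$, and on the isotropy algebra at $o=ie$, whose group is compact. It remains to prove that $\tau(h_k)=0$ for every $k$.

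Suppose that $k$ is not linked. As in \cite[Section 4]{AN}, a complex hyperbolic factor splits off. Indeed, by Theorem \ref{nja}(c) and (d), $D$ is the product of the Siegel model of a ball in $\CC x_k\oplus U_k$ with a Siegel domain in the remaining variables. Then $h_k$ lies in a simple subalgebra of $\g$, and $\tau(h_k)=0$.

Suppose that $k$ is linked. The line $o+\CC x_k$ meets $D$ in the set $\Sigma$ of points $p(w)=o+(w-i)x_k$ with $w\in\HH$. By Proposition \ref{mixed}, $f=F\circ p$ satisfies $f''=\gamma f'$ with $\gamma'=\gamma^2/2$. Since $f$ is bounded, $\gamma\not\equiv0$ on $\Sigma$. Therefore
\[
\gamma=-\frac2{w-w_0},\qquad f(w)=f_0+\frac{f_1}{w-w_0},
\]
for some $w_0\in\CC$ and $f_0,f_1\in\CC^n$.

The automorphism $e^{t\ad h_k}$ sends $p(w)$ to $p(e^tw)$. Let $F_\infty\in\cK$ be a limit, as $t\to\infty$, of the normalizations of $F\circ e^{t\ad h_k}$. The pole $e^{-t}w_0$ tends to $0$, so
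\[
F_\infty(p(w))=\Big(\frac1w+i\Big)x_k .
\]
The convex domain $F_\infty(D)$ thus contains the line $\R x_k$, and is invariant under translation along it. The corresponding element of $\g$ is tangent to $\Sigma$ and restricts there to $-w^2\partial_w$.

Let $\mathfrak m\subset\g$ be the subalgebra of fields tangent to $\Sigma$. It also contains $x_k$ and $h_k$, so restriction to $\Sigma$ maps $\mathfrak m$ onto $\mathfrak{sl}(2,\R)$. The kernel lies in the isotropy algebra at $o$. Hence $\tau|_{\mathfrak m}$ descends to a character of $\mathfrak{sl}(2,\R)$, and $\tau(h_k)=0$.
\end{proof}

\section{Examples}\label{sec:ex}

The first example shows that boundedness is needed in Theorem \ref{main}, and that non-homogeneous cones occur in Theorem \ref{siegel}.

\begin{example}\label{tube}
There are non-homogeneous convex cones $\Omega\subset\R^3$ without lines on which $\Aut(\Omega)$ acts cocompactly. One may take the cones over the divisible convex sets of Kac and Vinberg; see \cite{Be}. The tube $\R^3+i\Omega$ is then a quasi-homogeneous proper convex domain. By Proposition \ref{homogeneous} it has no bounded convex realization. In particular, it is not symmetric.
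\end{example}

The second example shows that translations alone do not force the splitting of Proposition \ref{split}.

\begin{example}
Let $B=\{|z_1|^2+|z_2|^4<1\}$. It is biholomorphic to the convex domain $\{\Imm z>|u|^4\}$, so it has a nonzero translation. Every automorphism of $B$ preserves the disc $\{z_2=0\}$, so $B$ is not symmetric. By Theorems \ref{finite} and \ref{main}, it has no quotient of finite volume and is not quasi-homogeneous.
\end{example}

\begin{remark}
Proposition \ref{growth} uses no automorphisms. It shows that every bounded convex domain in $\CC^n$ has volume entropy exactly $2n$ with respect to the Kobayashi distance.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ab} H. Abels, \emph{Parallelizability of proper actions, global $K$-slices and maximal compact subgroups}, Math. Ann. \textbf{212} (1974), 1--19.

\bibitem{AN} A. Andrada and A. J. N\'u\~nez Sullca, \emph{$\varphi$-symmetric Sasakian Lie algebras}, arXiv:2611.14213.

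\bibitem{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

\bibitem{Be} Y. Benoist, \emph{A survey on divisible convex sets}, in: Geometry, Analysis and Topology of Discrete Groups, International Press (2008), 1--18.

\bibitem{Bo} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

\bibitem{BS} F. Bracci and A. Saracco, \emph{Hyperbolicity in unbounded convex domains}, Forum Math. \textbf{21} (2009), 815--825.

\bibitem{BBI} D. Burago, Yu. Burago and S. Ivanov, \emph{A Course in Metric Geometry}, American Mathematical Society (2001).

\bibitem{De} J.-P. Demailly, \emph{Mesures de Monge--Amp\`ere et mesures pluriharmoniques}, Math. Z. \textbf{194} (1987), 519--564.

\bibitem{DF} H. Donnelly and C. Fefferman, \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. \textbf{118} (1983), 593--618.

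\bibitem{Fr1} S. Frankel, \emph{Complex geometry of convex domains that cover varieties}, Acta Math. \textbf{163} (1989), 109--149.

\bibitem{Fr2} S. Frankel, \emph{Applications of affine geometry to geometric function theory in several complex variables, I}, Proc. Sympos. Pure Math. \textbf{52}, Part 2 (1991), 183--208.

\bibitem{Fr3} S. Frankel, \emph{Locally symmetric and rigid factors for complex manifolds via harmonic maps}, Ann. of Math. \textbf{141} (1995), 285--300.

\bibitem{Ha} J. Hano, \emph{On Kaehlerian homogeneous spaces of unimodular Lie groups}, Amer. J. Math. \textbf{79} (1957), 885--900.

\bibitem{JP} M. Jarnicki and P. Pflug, \emph{Invariant Distances and Metrics in Complex Analysis}, 2nd ed., de Gruyter (2013).

\bibitem{Ka} C. Kai, \emph{A characterization of symmetric Siegel domains by convexity of Cayley transform images}, Tohoku Math. J. \textbf{59} (2007), 101--118.

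\bibitem{Le} L. Lempert, \emph{La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France \textbf{109} (1981), 427--474.

\bibitem{Li} V. Ya. Lin, \emph{Liouville coverings of complex spaces, and amenable groups}, Math. USSR-Sb. \textbf{60} (1988), 197--216.

\bibitem{LW} K. Liu and Y. Wu, \emph{Geometry of complex bounded domains with finite-volume quotients}, arXiv:1801.00459.

\bibitem{Mi} C. Miebach, \emph{Quotients of bounded homogeneous domains by cyclic groups}, Osaka J. Math. \textbf{47} (2010), 331--352; arXiv:0803.4476.

\bibitem{MT} N. Mok and I-H. Tsai, \emph{Rigidity of convex realizations of irreducible bounded symmetric domains of rank $\ge2$}, J. Reine Angew. Math. \textbf{431} (1992), 91--122.

\bibitem{Mo} G. D. Mostow, \emph{On maximal subgroups of real Lie groups}, Ann. of Math. \textbf{74} (1961), 503--517.

\bibitem{Na} A. M. Nadel, \emph{Semisimplicity of the group of biholomorphisms of the universal covering of a compact complex manifold with ample canonical bundle}, Ann. of Math. \textbf{132} (1990), 193--211.

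\bibitem{NA} N. Nikolov and L. Andreev, \emph{Boundary behavior of the squeezing functions of $\CC$-convex domains and plane domains}, Internat. J. Math. \textbf{28} (2017), 1750031.

\bibitem{PS} I. Piatetski-Shapiro, \emph{Automorphic Functions and the Geometry of Classical Domains}, Gordon and Breach (1969).

\bibitem{PW1} X. Pu and L. Wang, \emph{Geometry of bounded domains with piecewise smooth boundary}, arXiv:2604.27337.

\bibitem{PW2} X. Pu and L. Wang, \emph{Finite volume quotients of bounded domains with piecewise smooth boundary}, arXiv:2610.19807.

\bibitem{RS} S. Reich and D. Shoikhet, \emph{Nonlinear Semigroups, Fixed Points, and Geometry of Domains in Banach Spaces}, Imperial College Press (2005).

\bibitem{SV} H. Schneider and M. Vidyasagar, \emph{Cross-positive matrices}, SIAM J. Numer. Anal. \textbf{7} (1970), 508--519.

\bibitem{Su} T. J. Suffridge, \emph{The principle of subordination applied to functions of several variables}, Pacific J. Math. \textbf{33} (1970), 241--248.

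\bibitem{Ve} J. Vey, \emph{Sur les automorphismes affines des ouverts convexes saillants}, Ann. Scuola Norm. Sup. Pisa \textbf{24} (1970), 641--665.

\bibitem{Vi} E. B. Vinberg, \emph{The theory of convex homogeneous cones}, Trans. Moscow Math. Soc. \textbf{12} (1963), 340--403.

\bibitem{VGP} E. B. Vinberg, S. G. Gindikin and I. I. Piatetski-Shapiro, \emph{Classification and canonical realization of complex bounded homogeneous domains}, Trans. Moscow Math. Soc. \textbf{12} (1963), 404--437.

\bibitem{Ye} S.-K. Yeung, \emph{Geometry of domains with the uniform squeezing property}, Adv. Math. \textbf{221} (2009), 547--569.

\bibitem{Zi} A. Zimmer, \emph{Smoothly bounded domains covering finite volume manifolds}, J. Differential Geom. \textbf{119} (2021), 161--182.

\end{thebibliography}
\end{document}
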